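\documentclass[a4paper, 11pt]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath, amssymb}
\usepackage{hyperref}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fh}{\mathfrak{h}}

\newcommand{\ad}{\mathrm{ad}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\lc}{\mathrm{lc}}
\newcommand{\Nm}{\mathrm{N}}

\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Laz}{Laz}

\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
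\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title{On the $p$-adic Beilinson conjecture for CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $p$-adic Beilinson formula for the quadratic character of a CM field at all positive even integers, for every prime $p$ at which the maximal real subfield satisfies Leopoldt's conjecture. In particular, it holds unconditionally for all quartic CM fields. The proof identifies the residue of a $p$-adic zeta function of the light cone with a $p$-adic volume.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

A theorem of Borel \cite{Borel} expresses the values of a Dedekind zeta function at the integers $n\geq 2$ by regulators of higher $K$-groups. Let $E$ be a CM field of degree $2d$ with maximal real subfield $F$, let $\chi$ be the quadratic character of $E/F$, and let $n\geq 2$ be even. Then $K_{2n-1}(E)\otimes\Q$ has dimension $d$. Choose a basis $\kappa_1,\dots,\kappa_d$ and a CM type $\tau_1,\dots,\tau_d\colon E\to\Qb$. After embedding $\Qb$ in $\CC$ and in $\CC_p$, we can form
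\[
R_\infty=\det\big(\reg_\infty(\tau_i\kappa_j)\big),\qquad R_p=\det\big(\reg_p(\tau_i\kappa_j)\big),
\]
where $\reg_\infty$ is Beilinson's regulator and $\reg_p$ is the syntomic regulator, both normalized as in \cite{BBJR}. By Borel's theorem, $L(n,\chi)/R_\infty$ is a nonzero algebraic number whose square is rational.

The $p$-adic Beilinson conjecture predicts that the same number relates $R_p$ to a value of the $p$-adic $L$-function of Barsky, Cassou-Nogu\`es, and Deligne--Ribet \cite{CN, DR}. Writing $\omega$ for the Teichm\"uller character, the prediction is
\begin{equation}\label{eq:main}
L_p(n,\chi\omega^{1-n})=\prod_{\mathfrak p\mid p}\Big(1-\frac{\chi(\mathfrak p)}{\Nm\mathfrak p^{\,n}}\Big)\cdot\frac{L(n,\chi)}{R_\infty}\cdot R_p .
\end{equation}
It goes back to Perrin-Riou \cite{PR}. In this form it is due to Besser, Buckingham, de Jeu, and Roblot: it amounts to parts (1)--(3) of \cite[Conj.~3.18]{BBJR} for the Artin motive induced from $\chi$. Part (4) of their conjecture asserts that the two sides are nonzero. For the connection with the equivariant Tamagawa number conjecture see \cite{Nickel}.

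If $E$ is abelian over $\Q$, then \eqref{eq:main} is known by the work of Coleman \cite{Coleman} and Gros \cite{Gros}; see \cite[Prop.~4.17]{BBJR}. Bannai and Kings \cite{BK} have an analogous result for Katz's $p$-adic $L$-function of an imaginary quadratic field in which $p$ splits. These proofs depend on explicit cyclotomic or elliptic elements in $K$-theory. No such elements are available for a non-Galois quartic CM field, and as far as we know the published evidence in that case is numerical. Here we give a proof which uses no special elements:

\begin{thm*}
Let $E$ be a CM field and $p$ a prime. Assume that Leopoldt's conjecture holds for the maximal real subfield $F$ at $p$. Then \eqref{eq:main} holds for every even $n\geq 2$.
\end{thm*}

The prime $p$ may be $2$, it may ramify in $E$, and the primes of $F$ above it need not split in $E$. The hypothesis involves neither $n$ nor the extension $E/F$. By Brumer's theorem \cite{Brumer} it is satisfied whenever $F$ is abelian, and we obtain:

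\begin{cor*}
Let $E$ be any totally imaginary quadratic extension of a real abelian field, for example any quartic CM field. Then \eqref{eq:main} holds for all primes $p$ and all even $n\geq 2$. For fixed $E$ and $p$, both sides are nonzero for all but finitely many $n$.
\end{cor*}

For general $F$ we have not been able to remove the hypothesis. What we prove unconditionally is \eqref{eq:main} multiplied by the $p$-adic regulator of the units of $F$.

Here is an outline. Let $Q$ be a quadratic form over $F$ which has signature $(1,2n-1)$ at every real place and discriminant field $E$. By Siegel's mass formula, the zeta function counting orbits of lattice points in the forward light cone is essentially $L(s,\chi)\zeta_F(s-n+1)$. Its residue at $s=n$ is a volume. We cut the light cone into simplicial cones, interpolate the zeta function $p$-adically, and show that the $p$-adic residue is obtained by evaluating the same differential form on the same homology class, with the locally analytic Poincar\'e lemma in place of the real one (Sections \ref{sec:measures} and \ref{sec:residue}). The reason is that both quantities come from cohomology classes of a group of affine transformations, and such a class is determined by its value on a torus. The cusps require a separate argument (Section \ref{sec:cone}). Finally, the half-spin representations turn the two volumes into the products of $R_\infty$ and $R_p$ with the corresponding unit regulators (Section \ref{sec:regulators}).

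The closest earlier result is Colmez's formula for the residue of the $p$-adic zeta function of $F$ \cite{Colmez}, which is the case of the totally positive cone in $F$. The use of cones and of an auxiliary prime is due to Shintani \cite{Shintani} and Cassou-Nogu\`es \cite{CN}. Cocycles of cone measures were studied in \cite{Steele, CDG}, and their relation to the equivariant cohomology of tori underlies \cite{BKL}. Deducing regulator formulas from volumes is Borel's method, and Huber and Kings \cite{HK, HK2} introduced Lazard's isomorphism as the $p$-adic substitute for integration in this context. The passage from hyperbolic volumes to $K_{2n-1}$ via half-spin representations is Goncharov's \cite{Goncharov}. We use Tamme's description \cite{Tamme} of Lazard's isomorphism by the de Rham complex.

\subsection*{Notations and conventions}

Embeddings $\Qb\subset\CC$ and $\Qb\subset\CC_p$ are fixed throughout. Group homology and cohomology always refer to abstract groups. We write $C^{\lc}$ for locally constant functions and $\N=\{0,1,\dots\}$.

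Let $S$ be a finite set of primes containing $p$, and let $\theta$ be a ray class character of $F$. A superscript $S$ indicates that the Euler factors above $S$ are removed. If $\theta$ is totally even, then by \cite{CN, DR} there is a continuous function $L^S_p(s,\theta)$ of $s\in\Z_p$, except for an at most simple pole at $s=1$ when $\theta=1$, such that
\begin{equation}\label{eq:interpolation}
L_p^S(1-j,\theta)=L^S(1-j,\theta\omega^{-j})\qquad(j\geq 2).
\end{equation}
For all other $\theta$ the right-hand side vanishes, and we put $L^S_p=0$. We write $L_p=L_p^{\{p\}}$. The residues of $L^S(s,1)$ and $L_p^S(s,1)$ at $s=1$ are denoted by $r_\infty$ and $r_p$.

\section{Measures attached to simplices}
\label{sec:measures}

In this section, we attach $p$-adic measures to possibly unbounded simplices. They form a cocycle for a group of affine transformations, and we determine its cohomology class (Proposition \ref{prop:affine}).

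Let $V$ be an oriented $\Q$-vector space of dimension $N\geq1$. Let $L\subset V$ be a lattice, and let $dx$ be the positive volume form giving it covolume $1$. Fix $S\ni p$ as above and a prime $\ell\notin S$, and put
\[
\Lambda=L[1/\ell],\qquad L_S=\prod_{q\in S}L\otimes\Z_q,\qquad V_\ell=V\otimes\Q_\ell .
\]
Let $C\subset V_\R$ be a nonempty open convex cone whose closure contains no line. Let $H$ be a group acting linearly on $V$ and preserving $\Lambda$, $C$, and the orientation. Then $\det h=|\det h|_\ell^{-1}$ for all $h\in H$.

We view the group ring $R=\Qb[\Lambda]$ as the ring of finitely supported functions on $\Lambda$. It acts on all functions $\Lambda\to\Qb$ by convolution. Let $\Sigma\subset R$ be the multiplicative set generated by the elements $1-\zeta[v]$, where $v\in\Lambda$ and $\zeta$ is a root of unity of order divisible by $\ell$. Let $\cM$ be the $R$-module of functions $\Phi$ such that $r\Phi\in R$ for some $r\in\Sigma$.

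\begin{lemma}\label{lem:mu}
The map sending $[v]$ to the Dirac measure at $v$ extends uniquely to an $R$-linear map $\mu$ from $\cM$ to the bounded $\CC_p$-valued measures on $L_S$. It is $\Lambda\rtimes H$-equivariant. For $g\in C^{\lc}(L_S,\Qb)$ and $\Phi\in\cM$ we have $g\Phi\in\cM$ and $\mu(g\Phi)=g\mu(\Phi)$.
\end{lemma}
\begin{proof}
If $m$ is prime to $\ell$, then $1-\zeta[v]$ divides the $p$-adic unit $1-\zeta^m$ in $\cO_{\CC_p}[L/mL]$. So the elements of $\Sigma$ become invertible in the ring of measures. This gives existence and uniqueness, and uniqueness gives equivariance. For the last assertion we may assume that $g$ is a character. Multiplication by $g$ is then an automorphism of both rings, and it preserves $\Sigma$.
\end{proof}

Let $\cS_\ell$ be the space of locally constant, compactly supported functions $V_\ell\to\Qb$. The Fourier transform $\phi\mapsto\hat\phi$ identifies it with the analogous space on the dual $V_\ell^*$. We write $\vol_\ell(\phi)=\hat\phi(0)$ for the integral of $\phi$, where $L_\ell=L\otimes\Z_\ell$ has volume $1$. We call $\phi$ \emph{balanced along} $v\in V$ if $\hat\phi$ is supported in $\{\xi\mid\xi(v)\neq0\}$.

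A \emph{finite point} is an element $a\in V_\R$, and an \emph{infinite point} is a nonzero $v\in V\cap\overline C$. We represent them by $(1,a)$ and $(0,v)$ in $\R\oplus V_\R$. For a tuple $s$ of $N+1$ points, let $\sgn(s)\in\{0,\pm1\}$ be the sign of the determinant of the representatives. Let $1_s$ be the characteristic function of the set of $x\in V_\R$ such that $(1,x)$ is a combination of them with positive coefficients. A \emph{wall} of an arbitrary tuple is a set $\{x\mid(1,x)\in W\}$, where $W$ is a proper subspace spanned by some of the representatives. For a tuple $s$ of $N+2$ points with faces $s_i$ we have
\begin{equation}\label{eq:cocycle}
\sum_i(-1)^i\sgn(s_i)1_{s_i}=0\quad\text{outside the walls of $s$.}
\end{equation}
Indeed, the representatives lie in an open half space, and an affine map from an $(N+1)$-simplex to $\R^N$ has degree $0$ on the boundary.

\begin{lemma}\label{lem:geometric}
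Let $\sgn(s)\neq0$, and let $\phi\in\cS_\ell$ be balanced along the infinite points $v_1,\dots,v_k$ of $s$. After rescaling the $v_i$ by positive rational numbers, the function $1_s\phi$ on $\Lambda$ is a finite linear combination of functions
\begin{equation}\label{eq:geometric}
\sum_{m\in\N^k}\zeta_1^{m_1}\cdots\zeta_k^{m_k}\,[x+m_1v_1+\dots+m_kv_k],
\end{equation}
where $1_s(x)=1$ and each $\zeta_i$ has order divisible by $\ell$. In particular, $1_s\phi\in\cM$.
\end{lemma}
\begin{proof}
First scale the $v_i$ into $L$. For large $j$, the function $\phi$ is supported on $\ell^{-j}L_\ell$, where it is a finite combination of characters given by points $\xi$ of the support of $\hat\phi$. Since this support is compact, we can take $j$ so large that these characters are nontrivial on every $\ell^{-j}v_i$. Replace $v_i$ by $\ell^{-j}v_i$. The region defined by $s$ is the disjoint union of the translates of a bounded set under $\sum_i\N v_i$, and the lemma follows.
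\end{proof}

\begin{rem}\label{rem:stalks}
We will often use complexes of the following kind. Let $D$ be the space of compactly supported sections of a sheaf of vector spaces on a locally profinite space $Y$. For $O\subset Y$ open, let $D(O)$ be the subspace of sections supported in $O$. Given a simplicial set and, for each simplex $s$, an open set $O_s$ contained in those of its faces, we get a complex $\bigoplus_sD(O_s)$. Taking compactly supported sections is exact, so its homology can be computed stalkwise. If the simplicial set $\{s\mid y\in O_s\}$ is empty or acyclic for each $y\in Y$, the complex is a resolution of $D(\bigcup_sO_s)$. To prove acyclicity, it is enough to find, for any finitely many simplices, a vertex which can be joined to all of them.
\end{rem}

Let $C^{\an}(L_S)$ be the space of $\CC_p$-valued functions which are locally analytic in the $p$-component and locally constant in the other components. Let $\Omega^*(L_S)$ be the corresponding de Rham complex. Put $A=\Lambda\rtimes H$ and
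\[
\cA=\cS_\ell\otimes_{\Qb}C^{\an}(L_S),\qquad\cA^0=\ker(\vol_\ell)\otimes_{\Qb}C^{\an}(L_S).
\]
The map $\phi\otimes f\mapsto\vol_\ell(\phi)f\,dx$ is an isomorphism of $A$-modules $\cA/\cA^0\cong\Omega^N(L_S)$. Through the Fourier transform in the first variable, we regard $\cA$ as a space of sections over $V_\ell^*\times L_S$.

Let $\cV=H\times(V\cap C)$ with the diagonal, hence free, action of $H$. An element of $\cV$ is regarded as an infinite point via its second component, and $\Lambda$ acts trivially on $\cV$. For a tuple $s$ in $V_\R\sqcup\cV$, let $O_s$ be the set of $(\xi,x)$ such that $\xi(v)\neq0$ for all infinite points $v$ of $s$, and such that $x$ is not in the closure in $L_S$ of the set of points of $\Lambda$ on the walls of $s$. Put
\[
J=\bigoplus_s\cA(O_s),
\]
and let $J^\infty\subset J$ be the subcomplex given by the tuples without finite points. These tuples have no nonempty walls, so $J^\infty$ is a resolution of $\cA^0$. The complex $J$ is a resolution of $\cA$. Indeed, given finitely many tuples, a finite point outside a countable union of proper affine subspaces can be joined to all of them without producing new points of $\Lambda$ on the walls.

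For a tuple $s$ of $N+1$ points and $\phi\otimes f\in\cA(O_s)$ we define
\[
\Theta(s\otimes\phi\otimes f)=\sgn(s)\int_{L_S}f\,d\mu(1_s\phi),
\]
which is understood to be $0$ if $\sgn(s)=0$. By \eqref{eq:cocycle} and Lemma \ref{lem:mu}, this is an $A$-invariant $N$-cocycle on $J/J^\infty$. It therefore defines a linear form
\[
\Theta\colon H_N(A,\Omega^N(L_S))\to H_N\big((J/J^\infty)_A\big)\to\CC_p .
\]

There is a second natural linear form on this space. Suppose that a group acts on a convex open subset of a real vector space, or on a $p$-adic manifold. By the Poincar\'e lemma (see \cite[\S4]{Tamme} for the $p$-adic case), the de Rham complex is a resolution of the locally constant functions. So a closed invariant $j$-form $\eta$ has a class in the $j$-th cohomology of the group with coefficients in the locally constant functions. We call it $c_\infty(\eta)$ in the real case and $c_p(\eta)$ in the $p$-adic case. These classes are compatible with products and pull-backs. There is a sign $\epsilon$, depending only on $N$, such that
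\begin{equation}\label{eq:sign}
\epsilon\langle c_\infty(\eta),y\rangle=\int_y\eta
\end{equation}
for affine actions, $N$-forms $\eta$, and $N$-cycles $y$, which are realized by straight simplices. In the same way, the de Rham resolution gives a morphism $\Omega^N(L_S)\to C^{\lc}(L_S)[N]$ in the derived category of $A$-modules. We compose it with $\epsilon$ times the Haar integral of total mass $1$ and get
\[
I\colon H_N(A,\Omega^N(L_S))\to\CC_p .
\]

\begin{prop}\label{prop:affine}
We have $\Theta=I$.
\end{prop}
\begin{proof}
We first show that the source is spanned by $[L]\otimes dx$, where $[L]\in H_N(L,\Z)$ is the fundamental class. A function on $\Z_p^N$ is locally analytic if and only if its Mahler coefficients decay geometrically, and the difference operators shift these coefficients. So the Koszul complex shows that $H_j(\Z^N,C^{\an}(\Z_p^N))=0$ for $j<N$. Now let $L'=\ell^{-i}L$. The module $C^{\an}(L_S)$ is the union of the modules $C^{\an}(L_p\times L/mL)$, where $m$ is a product of primes in $S\setminus\{p\}$, and each of these is induced from the $mL'$-module $C^{\an}(L_p)$. Hence $H_j(L',\Omega^N(L_S))=0$ for $j<N$. In degree $N$ we get the invariants, which are spanned by $dx$. The transition maps for increasing $i$ are multiplication by the index. So the homology of $\Lambda$ vanishes below degree $N$ and is spanned by $[L]\otimes dx$ in degree $N$. The Hochschild--Serre spectral sequence gives the claim.

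Choose a basis of $L$, and translate the parallelepiped it spans by a point of $V_\R$ which lies on no rational affine hyperplane. Its standard triangulation, with coefficient $1_{L_\ell}\otimes1$, represents $[L]\otimes dx$. The parallelepiped contains exactly one point of $L$, so $\Theta([L]\otimes dx)=1$. On the other hand, $c_p(dx)$ and $c_\infty(dx)$ come from one class in $H^N(L,\Q)$, defined by the polynomial de Rham complex. So \eqref{eq:sign} gives $I([L]\otimes dx)=\int_{V_\R/L}dx=1$.
\end{proof}

\section{Zeta values of cones and invariant differential forms}
\label{sec:residue}

We now specialize Proposition \ref{prop:affine} to cones with vertex $0$, and we prove its real counterpart. We keep the notation of Section \ref{sec:measures}.

Let $P$ be a homogeneous polynomial on $V$, defined over $\Q$ and positive on $C$, and let $n$ be an integer with $n\deg P=N$. Assume that $P(hx)=t(h)P(x)$ with $t(h)^n=\det h$ for all $h\in H$. Then the form
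\[
\eta=P^{-n}dx
\]
is $H$-invariant. Let $X\subset L_S$ be an $H$-stable compact open set such that $P(x_p)\in\Z_p^\times$ for all $x\in X$. We let $H$ act on $\cS=\cS_\ell\otimes C^{\lc}(X,\Qb)$ by
\[
(h\phi)(x)=\det(h)\,\phi(h^{-1}x).
\]
With this action, the map $\vol_\ell\colon\cS\to C^{\lc}(X,\Qb)$, the total Haar integral $\vol\colon\cS\to\Qb$, and the map $\cS\to\cA$, $\phi\mapsto\phi P^{-n}$, are equivariant. Let $\cS^0$ be the kernel of $\vol_\ell$. We also regard elements of $\cS$ as functions on $\Lambda$.

\begin{dfn}
Let $\sigma$ be a tuple of infinite points. An element of $\cS$ is \emph{adapted} to $\sigma$ if it is balanced along each entry of $\sigma$, and vanishes whenever $x_p\in W\otimes\Q_p$ for a proper subspace $W\subset V$ spanned by entries of $\sigma$.
\end{dfn}

Let $K$ be the complex with $K_j=\bigoplus_{\sigma\in\cV^{j+1}}\cS$. Let $K^{\ad}\subset K$ be the subcomplex of chains with adapted coefficients.

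\begin{lemma}\label{lem:resolution}
The complexes $K$ and $K^{\ad}$ are resolutions of $\cS$ and $\cS^0$ by induced $H$-modules.
\end{lemma}
\begin{proof}
The modules are induced because $H$ acts freely on $\cV$, and the assertion about $K$ is clear. For $K^{\ad}$ we apply Remark \ref{rem:stalks} at a point $(\xi,x)\in V_\ell^*\times X$. If $\xi=0$, no tuple is allowed. If $\xi\neq0$, a vector $v\in V\cap C$ can be joined to finitely many allowed tuples as soon as $\xi(v)\neq0$ and $v\notin W\otimes\Q_p+\Q_px_p$ for finitely many subspaces $W$ of dimension at most $N-2$. Such vectors exist, as $V\cap C$ is Zariski dense.
\end{proof}

The canonical Riemannian metric of the convex cone $C$ is invariant under $H$. For an $N$-tuple $\sigma$ of infinite points and $x\in C$, let $w_\sigma(x)$ be the proportion of the unit tangent vectors at $x$ which point into the closed cone spanned by $\sigma$, multiplied by the sign of $\det\sigma$. It is $0$ if $x$ is not in that cone. By \eqref{eq:cocycle}, the functions $w_\sigma$ satisfy the cocycle relation at every point of $C$. For $\operatorname{Re}s>n$ we put
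\[
Z(\sigma\otimes\phi,s)=\sum_{x\in\Lambda\cap C}w_\sigma(x)\phi(x)P(x)^{-s}.
\]
If $\phi$ is adapted to $\sigma$, then $w_\sigma\phi=\sgn(0,\sigma)1_{(0,\sigma)}\phi$ on $\Lambda$. In this case we also put, for $k\in\Z$,
\[
Z_p(\sigma\otimes\phi,k)=\int_XP^{-k}\,d\mu(w_\sigma\phi).
\]
Thus $Z(-,s)$ is an $(N-1)$-cocycle on $K$, and $Z_p(-,k)$ is an $(N-1)$-cocycle on $K^{\ad}$. Replacing a chain by its image under $h\in H$ multiplies them by $t(h)^{n-s}$ and $t(h)^{n-k}$. The following variant of a theorem of Shintani is proved in the Appendix.

\begin{lemma}\label{lem:values}
For $z\in K^{\ad}_{N-1}$, the function $Z(z,s)$ is entire, and $Z(z,-k)=Z_p(z,-k)\in\Qb$ for all integers $k\geq0$.
\end{lemma}

In particular, $Z(-,n)$ and $Z_p(-,n)$ are defined on the coinvariants $(K^{\ad}_{N-1})_H$.

\begin{prop}\label{prop:residue}
Let $y\in(K_N)_H$ be a chain whose boundary $z$ lies in $(K^{\ad}_{N-1})_H$. Then $\vol_\ell(y)$ and $\vol(y)$ are $N$-cycles of $H$, and
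\[
Z(z,n)=\epsilon\,\langle c_\infty(\eta),\vol(y)\rangle,\qquad
Z_p(z,n)=\epsilon\int_X\langle c_p(\eta),\vol_\ell(y)\rangle ,
\]
where the integral is taken with respect to the Haar measure of $L_S$.
\end{prop}
\begin{proof}
The first assertion holds because $\vol_\ell$ vanishes on $K^{\ad}$.

We begin with the real formula. Write $\eta=d\log P\wedge\eta'$, where $\eta'$ is the contraction of $\eta/\deg P$ with the Euler vector field. The form $\eta'$ is closed and $H$-invariant. Comparing the lattice sum with the integral over the part of the cone where $P\geq1$, we get
\[
\lim_{s\downarrow n}\,(s-n)Z(u,s)=\int_{\vol(u)}\eta'\qquad(u\in K_{N-1}).
\]
Lift $y$ to $K$ and $z$ to $K^{\ad}$, and write $z=\partial y+\sum_j(1-h_j)u_j$. Then $Z(z,s)=\sum_j(1-t(h_j)^{n-s})Z(u_j,s)$, and therefore
\[
Z(z,n)=\sum_j\log t(h_j)\int_{\vol(u_j)}\eta' .
\]
Since $\partial\vol(y)=\sum_j(h_j-1)\vol(u_j)$, the right-hand side is the integral of $\log P\cdot\eta'$ over $\partial\vol(y)$. By Stokes' theorem it equals $\int_{\vol(y)}\eta$, and \eqref{eq:sign} applies.

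For the $p$-adic formula, consider the mapping cylinder $J^0$ of the augmentation $K^{\ad}\to\cS$. It is spanned by the chains $\sigma\otimes\phi$ and $(0,\sigma)\otimes\phi$ with $\phi$ adapted to $\sigma$, and by the chains $(0)\otimes\phi$ with $\phi\in\cS$. It is a resolution of $\cS$. Multiplication of the coefficients by $P^{-n}$ gives an $H$-equivariant map of pairs $(J^0,K^{\ad})\to(J,J^\infty)$. On the quotients it induces the map
\[
C^{\lc}(X,\Qb)=\cS/\cS^0\to\cA/\cA^0=\Omega^N(L_S),\qquad g\mapsto g\eta .
\]
The connecting morphism $J^0/K^{\ad}\to K^{\ad}[1]$ is given by $(0,\sigma)\otimes\phi\mapsto\sigma\otimes\phi$, and by definition
\[
\Theta\big((0,\sigma)\otimes\phi P^{-n}\big)=Z_p(\sigma\otimes\phi,n).
\]
So the pull-back of $\Theta$ to $H_N(H,\cS/\cS^0)$ is the composite of $Z_p(-,n)$ with the connecting homomorphism to $H_{N-1}(H,\cS^0)$. Computed by means of $K$, this homomorphism sends $\vol_\ell(y)$ to $z$. Hence $Z_p(z,n)=\Theta(\vol_\ell(y)\eta)$. By Proposition \ref{prop:affine} this is $I(\vol_\ell(y)\eta)$, which is the asserted value.
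\end{proof}

\section{The light cone}
\label{sec:cone}

The aim of this section is to construct a chain $y$ as in Proposition \ref{prop:residue} for which the two zeta values are multiples of $L(n,\chi)$ and $L_p(n,\chi\omega^{1-n})$ (Corollary \ref{cor:Lvalues}).

Let $E$, $F$, $d$, $\chi$, $n$ be as in the Introduction, and write $E=F(\sqrt\delta)$. Let $V=F^{2n}$ with the quadratic form
\[
Q(x)=x_1^2-x_2^2-\dots-x_{2n-1}^2+\delta x_{2n}^2 ,
\]
and let $G=\Spin(Q)$. Since $n$ is even, the center of the even Clifford algebra is $E$. We take $N=2nd$ and $P=\Nm_{F/\Q}\circ Q$. We let $C$ be the set where $Q(x)$ and $x_1$ are totally positive, a product of $d$ forward light cones.

Let $S$ contain $2$, $p$, the primes ramified in $E$, and the primes above which $\delta$ is not a unit. For each finite place $v$, the form $Q$ represents all of $F_v^\times$. So we can choose an $\cO_F$-lattice $L$ which is the standard one outside $S$ and satisfies $Q(L_v)\supset\cO_v^\times$ for $v$ above $S$. Let $X\subset L_S$ be the set where $Q$ is a unit. The image under $Q$ of the Haar measure of $X$ has a density $\alpha_S$ on $\prod_{v\mid S}\cO_v^\times$. It is positive, rational, and constant on square classes. We put
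\[
\phi_S=1/(\alpha_S\circ Q)\in C^{\lc}(X,\Q),\qquad\phi=1_{L_\ell}\otimes\phi_S\in\cS .
\]
Let $\Gamma\subset G(F)$ be a torsion-free congruence subgroup stabilizing $L$, and let $U$ be the group of totally positive units of $F$. The group $\Gamma\times U$ fixes $\phi$ and acts freely on the rays of $C$.

\begin{lemma}\label{lem:Siegel}
There is a positive rational number $c$ such that, for $\operatorname{Re}s\gg0$,
\[
Z_0(s):=\sum_{x\in(L\cap C)/(\Gamma\times U)}\phi(x)P(x)^{-s}=c\sum_\psi L^S(s,\chi\psi)L^S(s-n+1,\psi),
\]
where $\psi$ runs through the characters of the narrow class group of $F$.
\end{lemma}
\begin{proof}
For totally positive $m\in F$, let $r(m)$ be the sum of $\phi(x)$ over the $\Gamma$-orbits of vectors $x\in L\cap C$ with $Q(x)=m$. It vanishes unless $m$ is integral and prime to $S$. Siegel's mass formula \cite{Siegel} says that
\[
r(m)=\mathrm{const}\cdot\Nm(m)^{n-1}\prod_{v\nmid\infty}\alpha_v(m),
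\]
where the positive constant is independent of $m$, and $\alpha_v$ is the density of the image under $Q$ of the local Haar measure weighted by $\phi$. (In adelic terms: the stabilizer of $x$ in $G$ is simply connected. Hence $G(F)$ is transitive on the vectors of norm $m$ in $V\cap C$, and $G(F_v)$ is transitive on those in $V\otimes_FF_v$ for finite $v$. The formula follows from strong approximation for $G$ and the fact that the stabilizer has Tamagawa number $1$ \cite{Weil}.)

By our choice of $\phi_S$, the factors above $S$ contribute $1$. At any other place $Q$ is unimodular, and with $q=\Nm v$ one has the classical value
\[
\alpha_v(m)=(1-\chi(v)q^{-n})\sum_{j=0}^{v(m)}(\chi(v)q^{1-n})^j .
\]
Hence $r(m)=r(1)\sum_{\mathfrak a\mathfrak b=(m)}\chi(\mathfrak a)\Nm\mathfrak b^{\,n-1}$, and $r(1)$ is a positive rational number. Now sum over $m$ modulo $U^2$, and detect the narrowly principal ideals by the characters $\psi$.
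\end{proof}

The quotient of $C$ by $\Gamma\times U$ and homotheties is not compact in general, so we have to allow vertices on the boundary. An \emph{ideal vertex} is a nonzero vector of $V$ in the boundary of $C$. It is isotropic, and the $F$-line it spans is called a \emph{cusp}. There are finitely many cusps modulo $\Gamma$. For each cusp $Fe$ in a set of representatives, choose a decomposition $V=Fe\oplus W\oplus Fe'$ with $Q(ae+w+be')=ab+Q(w)$. There is a cocharacter $g$ of $G$ such that $g(u)$ acts by $(a,w,b)\mapsto(u^2a,w,u^{-2}b)$.

Fix a prime $\lambda$ of $F$ above $\ell$, and let $\varpi_0$ generate a positive power of $\lambda$. Replacing $\varpi_0$ by a power, we may assume that each of the finitely many elements $g(\varpi_0)$ stabilizes $L_v$ for all $v\neq\lambda$. Let $\Gamma_\ell$ be the stabilizer of $\Lambda$ in $G(F)$, and put
\[
\varpi=\varpi_0^2,\qquad\nu=\Nm(\varpi),\qquad\cG=\Gamma_\ell\times U,\qquad H=\cG\times\varpi^{\Z}.
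\]
The hypotheses of Section \ref{sec:residue} are satisfied, with $t=1$ on $\cG$ and $t(\varpi)=\nu^2$. We write $\Pi$ for the operator $\nu^{-2n}\varpi$, which acts on functions by $f\mapsto f(\varpi^{-1}\,\cdot\,)$.

Consider the tuples whose entries are elements of $\cV$ or ideal vertices, and whose ideal entries all lie on one cusp. Let $\cK$ be the complex of chains on these tuples with coefficients in $\cS$, modulo the tuples with only ideal entries. It has subcomplexes
\[
\cK^{\ad}\subset\cK'\subset\cK ,
\]
where $\cK^{\ad}$ has adapted coefficients, and $\cK'$ has coefficients which are balanced along the ideal entries. These complexes and their quotients consist of induced $H$-modules. The definitions of $Z$ and $Z_p$ extend to $\cK$ and $\cK^{\ad}$. We show in the Appendix that $Z$ converges for $\operatorname{Re}s\gg0$ and that Lemma \ref{lem:values} holds for $\cK^{\ad}$.

\begin{lemma}\label{lem:comparison}
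The map $K/K^{\ad}\to\cK'/\cK^{\ad}$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
For a tuple with only ideal entries, balanced coefficients are adapted, because $Q$ does not vanish on $X$. So the quotient $\cK'/\cK^{\ad}$ is unchanged if these tuples are retained in both complexes. The proof of Lemma \ref{lem:resolution} shows that the two complexes then become resolutions of $\cS$ and $\cS^0$.
\end{proof}

By a theorem of Ash \cite[Ch.~II]{AMRT}, there is a $\Gamma\times U$-invariant fan of rational polyhedral cones in $\overline C$ which covers $C$ and has finitely many orbits. We pass to its barycentric subdivision. The cones are then simplicial, with invariantly ordered primitive generators. The ideal generators of any one cone lie on a single cusp, because the sum of two ideal vertices on different cusps is in $C$. Lift the other generators equivariantly to $\cV$, and let $z_0$ be the sum of a set of representatives of the $N$-dimensional cones, each with the sign of its determinant. Every face of codimension one meets $C$ and bounds exactly two cones. So $z_0\otimes\phi$ is a cycle in $\cK_{\Gamma\times U}$. The solid angles around any point of $C$ add up to $1$, so that
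\begin{equation}\label{eq:Z0}
Z(z_0\otimes\phi,s)=Z_0(s).
\end{equation}

\begin{lemma}\label{lem:cusps}
The cycle $(1-\nu^2\Pi)(z_0\otimes\phi)$ is homologous in $\cK_\cG$ to a cycle $z_1$ of $\cK'_\cG$ with coefficients in $\cS_\ell\otimes\phi_S$.
\end{lemma}
\begin{proof}
The function $\phi_S$ is fixed by $\cG$ and by $\Pi$. In this proof we omit it and take coefficients in $\cS_\ell$. We have to show that $1-\nu^2\Pi$ kills the class of $z_0\otimes\phi$ in $H_{N-1}((\cK/\cK')_\cG)$.

The complex $\cK/\cK'$ is a direct sum over the cusps. Fix a cusp $Fe$ and a point $\xi\in V_\ell^*$. Let $B$ be the set of ideal vertices on the cusp, and let $B'$ be the subset where $\xi\neq0$. The stalk of the corresponding summand is the complex of all tuples in $\cV\cup B$, modulo those in $\cV\cup B'$ and those in $B$. It is acyclic if $B'\neq\emptyset$. If $B'=\emptyset$, that is, if $\xi$ vanishes on $F_\ell e$, its homology is $\Qb$ in degree $1$. So the homology of the summand is the space $\cS_e$ of test functions on $V_\ell/F_\ell e$, placed in degree $1$. Here $\cS_e$ is a quotient of $\cS_\ell$ by integration along the fibers. We obtain
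\[
H_{N-1}((\cK/\cK')_\cG)=\bigoplus_{Fe\bmod\cG}H_{N-2}(\cG_e,\cS_e),
\]
where the index $e$ denotes the stabilizer of the cusp. The same computation with constant coefficients shows that our class is a sum of classes coming from the groups $H_{N-2}((\Gamma\times U)_e,\Qb)$, through the map $\Qb\to\cS_e$ given by $\phi$. Here $Fe$ runs through our representatives modulo $\Gamma$. We treat one of them.

We use the coordinates $(w,b)$ on $V/Fe$. The unipotent radical of $G_e$ is isomorphic to $W$, and $m\in W$ acts by $(w,b)\mapsto(w+bm,b)$. The form $Q$ is definite on $W$. Hence $(\Gamma\times U)_e$ has a subgroup of finite index of the form $D=M\rtimes(g(U')\times U)$, where $M\subset W$ is an $\cO_F$-lattice and $U'\subset U$ has finite index. This is an orientable poly-$\Z$ group of dimension $(2n-2)d+2(d-1)=N-2$. So every $f\in\cS_e^D=H_{N-2}(D,\cS_e)$ defines a class $[f]\in H_{N-2}(\cG_e,\cS_e)$, and our class is a multiple of $[\bar\phi]$, where $\bar\phi$ is the image of $\phi$.

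The element $g(\varpi_0)\in\cG_e$ conjugates $D$ to its subgroup $\varpi M\rtimes(g(U')\times U)$, preserving the orientation. Corestriction in the top degree is the trace. Therefore
\[
[f]=[Tf],\qquad\text{where }Tf=\sum_{m\in M/\varpi M}m\,g(\varpi_0)f .
\]
The components of $\bar\phi$ away from $\lambda$ are fixed by $D$, $g(\varpi_0)$, and $\Pi$. We keep them fixed and let $f$ denote the component at $\lambda$. Then
\[
(Tf)(w,b)=\nu^{-1}\sum_{m\in M/\varpi M}f(w-bm,\varpi b),\qquad
(\Pi f)(w,b)=\nu^{-1}f(\varpi^{-1}w,\varpi^{-1}b).
\]
The function $Tf-\nu^{2n-3}f$ vanishes for $b=0$, and its class is $(1-\nu^{2n-3})[f]$. Since $\nu^{2n-3}\neq1$, it suffices to prove that $(1-\nu^2\Pi)[f]=0$ when $f$ has compact support in $\{b\neq0\}$. We have
\[
\big((\nu^2T\Pi)^jf\big)(w,b)=\sum_{m\in M/\varpi^jM}f(\varpi^{-j}(w-bm),b).
\]
For large $j$, the support of $f(-,b)$ lies in $\varpi^{-j}bM_\lambda$ for all $b$. The sum then vanishes for $w\notin bM_\lambda$, and for $w\in bM_\lambda$ it equals $\sum_{w'\in W_\lambda/bM_\lambda}f(w',b)$. So $(\nu^2\Pi)^j[f]$ is independent of $j$ for large $j$. As $\Pi$ is invertible, this proves the lemma.
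\end{proof}

\begin{prop}\label{prop:cycle}
There is an $(N-1)$-cycle $z$ of $\cK^{\ad}_\cG$ with
\[
Z(z,s)=(1-\nu^{2n-2s})(1-\nu^{2-2s})Z_0(s).
\]
Moreover, there is a chain $y\in(K_N)_H$ such that $\partial y$ lies in $K^{\ad}_H$ and is homologous to $z$ in $\cK^{\ad}_H$.
\end{prop}
\begin{proof}
By Lemmas \ref{lem:resolution} and \ref{lem:comparison}, the map $\vol_\ell$ identifies the homology of $(\cK'/\cK^{\ad})_\cG$ with $H_*(\cG,C^{\lc}(X,\Qb))$. The class of $z_1$ comes from $H_{N-1}(\cG,\Qb\phi_S)$, on which the central element $\varpi$ acts trivially. So $(1-\varpi)z_1$ is homologous in $\cK'_\cG$ to a cycle $z$ of $\cK^{\ad}_\cG$. The formula for $Z(z,s)$ follows from \eqref{eq:Z0}, because $\varpi$ multiplies $Z(-,s)$ by $\nu^{2n-2s}$.

In $\cK'_H$ the chain $(1-\varpi)z_1$ vanishes, so $z=\partial y'$ for some $y'$. By Lemma \ref{lem:comparison}, the class of $y'$ in $H_N((\cK'/\cK^{\ad})_H)$ is represented by a chain $y\in(K_N)_H$ with adapted boundary. This chain has the required property.
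\end{proof}

\begin{cor}\label{cor:Lvalues}
With $c'=2c(1-\nu^{2-2n})\in\Q^\times$ we have
\begin{align*}
Z(\partial y,n)&=c'\,r_\infty\log\nu\cdot L^S(n,\chi),\\
Z_p(\partial y,n)&=c'\,r_p\log_p\nu\cdot L_p^S(n,\chi\omega^{1-n}).
\end{align*}
\end{cor}
\begin{proof}
We may replace $\partial y$ by $z$. The first formula follows from Proposition \ref{prop:cycle} and Lemma \ref{lem:Siegel}, since only the term $\psi=1$ has a pole at $s=n$. For the second one, let $j=2(p-1)p^i$ with $i$ large. By Lemma \ref{lem:values} and \eqref{eq:interpolation},
\[
Z_p(z,n-j)=c\,(1-\nu^{2j})(1-\nu^{2-2n+2j})\sum_\psi L^S_p(n-j,\chi\psi\omega^{1-n})L_p^S(1-j,\psi).
\]
As $i\to\infty$, the function $P^j$ tends to $1$ uniformly on $X$, so the left-hand side tends to $Z_p(z,n)$. The product $(1-\nu^{2j})L_p^S(1-j,\psi)$ tends to $2r_p\log_p\nu$ if $\psi=1$, and to $0$ otherwise.
\end{proof}

\section{Invariant differential forms and regulators}
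\label{sec:regulators}

It remains to express the classes $c_\infty(\eta)$ and $c_p(\eta)$ by regulators. We do this by one computation in Lie algebra cohomology, and then prove the Theorem.

We first recall Lazard's isomorphism in the form given in \cite[\S4]{Tamme}. Let $\mathcal H$ be a compact $p$-adic Lie group with Lie algebra $\fh$. The de Rham resolution identifies the locally analytic cohomology of $\mathcal H$ with coefficients in $C^{\lc}(\mathcal H)$ with $H^*(\fh)$. The inclusion of the constants identifies $H^*_{\an}(\mathcal H,\Q_p)$ with $H^*(\fh)^{\mathcal H}$. We restrict to the abstract group. Then every $a\in H^*(\fh)^{\mathcal H}$ gives a class $\Laz(a)\in H^*(\mathcal H,\Q_p)$, whose image in $H^*(\mathcal H,C^{\lc}(\mathcal H))$ is the class $c_p$ of any left invariant form representing $a$. This property characterizes $\Laz(a)$, because the Haar integral splits off the constants. Consequently $\Laz$ is multiplicative and compatible with homomorphisms. We extend it $\CC_p$-linearly.

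Let $\mathsf p_n\in H^{2n-1}(\mathfrak{gl}_r,\Q)$, for $r\geq n$, be the primitive class which is the suspension of the $n$-th Chern class. For the ring of integers $\cO$ of a finite extension of $\Q_p$, put $b_p=\Laz(\mathsf p_n)\in H^{2n-1}(\GL_r(\cO),\CC_p)$. Since $n$ is even, the class $\mathsf p_n-\overline{\mathsf p}_n$ of the real Lie algebra $\mathfrak{gl}_r(\CC)$ comes from a unique class relative to $\mathfrak u_r$. The corresponding invariant form on the symmetric space defines the Borel class $b_\infty\in H^{2n-1}(\GL_r(\CC),\CC)$. Both classes are compatible with increasing $r$ and additive under block sums. Through the Hurewicz map they define homomorphisms on $K_{2n-1}$, and
\begin{equation}\label{eq:regulators}
b_\infty=\alpha\reg_\infty,\qquad b_p=\beta\reg_p ,
\end{equation}
where $\alpha,\beta\in\Q^\times$ depend only on $n$. The first equation is due to Beilinson; see \cite[Thm.~10.9]{Burgos}. The second is due to Huber and Kings, who show that $b_p$ is the syntomic Chern class \cite[\S1.3]{HK}; see \cite[\S5]{Tamme} for the agreement of the two descriptions of Lazard's map. We will not need the values of $\alpha$ and $\beta$.

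Let $u_1,\dots,u_d$ be a basis of $U\times\varpi^\Z$, and put
\[
\rho_\infty=\det(\log\tau_iu_j),\qquad\rho_p=\det(\log_p\tau_iu_j).
\]
Adding up the rows, we see that $\rho_\infty$ is $\pm\log\nu$ times the regulator of $U$, and that $\rho_p$ is $\pm\log_p\nu$ times its $p$-adic regulator. So $\rho_\infty\neq0$, and $\rho_p\neq0$ if and only if Leopoldt's conjecture holds for $F$ at $p$.

\begin{prop}\label{prop:regulators}
Let $y$ be as in Proposition \ref{prop:cycle}. There is a number $c_1\in\Qb$ such that
\[
Z(\partial y,n)=c_1\rho_\infty\,\alpha^dR_\infty,\qquad Z_p(\partial y,n)=c_1\rho_p\,(2\beta)^dR_p .
\]
\end{prop}
\begin{proof}
Let $\mathbf H=\operatorname{Res}_{F/\Q}(G\times\mathbf G_m)$, with Lie algebra $\fh$. Left multiplication on the even Clifford algebra is a representation $\Delta\colon G(F)\to\GL_r(E)$ with $r=2^{2n-2}$. Put $\cO_{(p)}=\cO_E\otimes\Z_{(p)}$. We choose the basis so that the stabilizer of $L_p$ in $G(F\otimes\Q_p)$ acts by integral matrices. Then $\Delta(\Gamma_\ell)\subset\GL_r(\cO_{(p)})$.

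Over $\Qb$, the group $\mathbf H$ is a product of $d$ copies of $\Spin_{2n}\times\mathbf G_m$. Let $a_i\in H^1(\fh,\Qb)$ be the differential of the $i$-th projection to $\mathbf G_m$, and let
\[
e_i=(\tau_i\Delta)^*\mathsf p_n-(\bar\tau_i\Delta)^*\mathsf p_n\in H^{2n-1}(\fh,\Qb).
\]
For a point $x$ with $P(x)\neq0$, defined over $\CC$ or over $\CC_p$, let $o_x$ be its orbit map. We claim that
\begin{equation}\label{eq:Lie}
[o_x^*\eta]=c_2\,e_1\cdots e_d\,a_1\cdots a_d\quad\text{in }H^N(\fh),
\end{equation}
with a constant $c_2\in\Qb$ which is independent of $x$. The set $\{P\neq0\}$ is one geometric orbit of the connected group $\mathbf H$, so we may take $x$ over $\Qb$. Up to a constant, $\eta$ is the product over $i$ of the forms $d\log Q_i\wedge\eta_i$, where $Q_i=\tau_iQ$, and $\eta_i$ is pulled back from projective space and restricts to an invariant volume form on the quadrics $\Spin_{2n}/\Spin_{2n-1}$. The form $d\log Q_i$ pulls back to $2a_i$. The form $\eta_i$ pulls back to a multiple of the suspension of the Euler class. The representations $\tau_i\Delta$ and $\bar\tau_i\Delta$ are equal multiples of the two half-spin representations. The difference of the Chern characters of the latter is $\pm\prod_{j=1}^n2\sinh(y_j/2)$, where the $\pm y_j$ are the weights of the standard representation. Its term of degree $n$ is the Euler class up to sign. Modulo decomposable classes, which the suspension kills, the $n$-th Chern class is a nonzero multiple of the $n$-th term of the Chern character. So $e_i$ is a nonzero multiple of the suspension of the Euler class, and \eqref{eq:Lie} follows.

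In the real case, $C$ is the quotient of $\mathbf H(\R)^0$ by a maximal compact subgroup. The relative Lie algebra cohomology injects into $H^*(\fh)$, because $H^*(S^{2n-1},\R)$ injects into $H^*(\Spin(2n),\R)$. So \eqref{eq:Lie} and the functoriality of van Est's isomorphism give
\[
c_\infty(\eta)=\pm c_2\prod_i(\tau_i\Delta)^*b_\infty\times\prod_i\log\tau_i
\]
in the cohomology of $H=\Gamma_\ell\times(U\times\varpi^\Z)$.

In the $p$-adic case, let $\mathcal H\subset\mathbf H(\Q_p)$ be the product of the stabilizer of $L_p$ in $G(F\otimes\Q_p)$ with $(\cO_F\otimes\Z_p)^\times$. It is compact, it receives $H$, and it acts trivially on $H^*(\fh)$. The projection of $X$ to $L_p$ is a finite union of open orbits $\mathcal Hx$. The class $c_p(\eta)\in H^N(\mathcal H,C^{\lc}(\mathcal Hx))$ and the constant class $\Laz[o_x^*\eta]$ have the same image in $H^N(\mathcal H,C^{\lc}(\mathcal H))$. Averaging over the stabilizer of $x$ splits the inclusion $C^{\lc}(\mathcal Hx)\to C^{\lc}(\mathcal H)$, so the two classes are equal. Thus $c_p(\eta)$ is the image of the constant class
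\[
\pm c_2\prod_i\big((\tau_i\Delta)^*b_p-(\bar\tau_i\Delta)^*b_p\big)\times\prod_i\log_p\tau_i ,
\]
with the same sign as before.

By Proposition \ref{prop:residue}, the two zeta values are $\epsilon$ times the values of these classes on one homology class, $\vol(y)\in H_N(H,\Qb)$. Only its K\"unneth component $y_0\otimes(u_1\wedge\dots\wedge u_d)$ contributes, where $y_0\in H_{(2n-1)d}(\Gamma_\ell,\Qb)$. The second factor yields $\rho_\infty$ and $\rho_p$. The Hopf algebra $H_*(\GL(\cO_{(p)}),\Q)$ is the free graded commutative algebra on the positive $K$-groups of $\cO_{(p)}$, tensored with $\Q$. So a product of $d$ primitive classes of degree $2n-1$ is evaluated on $\Delta_*y_0$ by taking the component in
\[
\bigwedge\nolimits^d\big(K_{2n-1}(\cO_{(p)})\otimes\Qb\big)=\Qb\cdot\kappa_1\wedge\dots\wedge\kappa_d
\]
and forming the determinant. Finally, $K_{2n-1}(F)\otimes\Q=0$, so complex conjugation acts on $K_{2n-1}(E)\otimes\Q$ by $-1$. Hence $b_p(\tau_i\kappa_j)-b_p(\bar\tau_i\kappa_j)=2b_p(\tau_i\kappa_j)$, and \eqref{eq:regulators} finishes the proof.
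\end{proof}

We also need Colmez's residue formula \cite{Colmez}. We rederive it here in order to have matching signs.

\begin{lemma}\label{lem:Colmez}
There is a number $c_0\in\Qb^\times$ such that $r_\infty\log\nu=c_0\rho_\infty$ and $r_p\log_p\nu=c_0\rho_p$.
\end{lemma}
\begin{proof}
Apply Section \ref{sec:residue} to $V=F$, $L=\cO_F$, the totally positive cone, the norm form, the exponent $1$ in place of $n$, and the group $U\times\varpi^\Z$. Let $X$ be the set of units of $L_S$, and let $\phi=1_{L_\ell}\otimes1_X$. A $U$-invariant simplicial fan gives a cycle $z_0\otimes\phi$ of $K_U$, this time without ideal vertices. As in Proposition \ref{prop:cycle}, the cycle $(1-\varpi)(z_0\otimes\phi)$ is homologous to an adapted cycle $z$, which bounds after taking coinvariants under $\varpi$. If $h$ is the narrow class number, then
\[
Z(z,s)=h^{-1}(1-\nu^{1-s})\sum_\psi L^S(s,\psi).
\]
As in Corollary \ref{cor:Lvalues}, we get $Z(z,1)=h^{-1}r_\infty\log\nu$ and $Z_p(z,1)=h^{-1}r_p\log_p\nu$. The form $\eta$ is an algebraic multiple of $d\log\tau_1\wedge\dots\wedge d\log\tau_d$. So the lemma follows from Proposition \ref{prop:residue} and the fact that $r_\infty\neq0$.
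\end{proof}

\begin{proof}[Proof of the Theorem]
Corollary \ref{cor:Lvalues}, Proposition \ref{prop:regulators}, and Lemma \ref{lem:Colmez} give
\[
c'c_0\,\rho_\infty L^S(n,\chi)=c_1\rho_\infty\alpha^dR_\infty,\qquad
c'c_0\,\rho_pL_p^S(n,\chi\omega^{1-n})=c_1\rho_p(2\beta)^dR_p .
\]
The first equation determines the algebraic number $c_1/(c'c_0)$. We insert it in the second. The factors $1-\chi(v)\Nm v^{-n}$ at the places above $S\setminus\{p\}$ occur on both sides and cancel. What remains is
\begin{equation}\label{eq:unconditional}
\rho_p\cdot L_p(n,\chi\omega^{1-n})=\rho_p\cdot\Big(\frac{2\beta}{\alpha}\Big)^{d}\prod_{\mathfrak p\mid p}\Big(1-\frac{\chi(\mathfrak p)}{\Nm\mathfrak p^{\,n}}\Big)\cdot\frac{L(n,\chi)}{R_\infty}\cdot R_p .
\end{equation}
This holds for all $E$ and $p$.

The rational number $2\beta/\alpha$ depends only on $n$, so we can determine it from one example. Take $E=\Q(\sqrt{-3})$ and $p=3$. Then $\rho_p\neq0$ and $\chi\omega^{1-n}=1$. The $3$-adic zeta function has no zeros, since $3$ is a regular prime, and \eqref{eq:main} is known in this case by \cite[Prop.~4.17]{BBJR}. Hence $2\beta/\alpha=1$. If Leopoldt's conjecture holds for $F$ at $p$, we can divide \eqref{eq:unconditional} by $\rho_p$ and obtain \eqref{eq:main}.
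\end{proof}

\begin{proof}[Proof of the Corollary]
The first assertion follows from the Theorem and \cite{Brumer}. As $n$ runs through the even integers, $\chi\omega^{1-n}$ runs through finitely many totally even characters. The $p$-adic $L$-function of each of them is a nonzero quotient of Iwasawa functions, so it has only finitely many zeros in $\Z_p$.
\end{proof}

\appendix
\section*{Appendix: Special values}

We prove Lemma \ref{lem:values} and its extension to the complex $\cK^{\ad}$ of Section \ref{sec:cone}. Let $\sigma=(v_1,\dots,v_N)$ be a linearly independent tuple occurring in $K$ or in $\cK$. We write a point of the cone spanned by $\sigma$ as $u=u'+u''$, where $u'$ is a combination of the entries lying in $C$, and $u''$ is a combination of the ideal entries.

If there are no ideal entries, then $P(u)\asymp|u|^{\deg P}$. Otherwise, each $Q_i=\tau_iQ$ vanishes identically on the complex span of the ideal entries, and its bilinear form is positive on every other pair of entries. Hence
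\begin{equation}\label{eq:size}
Q_i(u)\asymp|u'|\,|u| .
\end{equation}
For lattice points in $C$ we have $u'\neq0$, and so $|u'|\gg1$. This proves that $Z$ converges on $\cK$ for $\operatorname{Re}s\gg0$.

Fix a point $x$ in the interior of the cone. Let $D_i$ be the difference operator $f(u)\mapsto f(u+v_i)-f(u)$, and put $D^a=D_1^{a_1}\cdots D_N^{a_N}$ for $a\in\N^N$.

\begin{lemma}\label{lem:estimate}
For every compact set of complex numbers $s$ there is a constant $B$ with the following property. Let $j\geq1$, let $I\subset\{1,\dots,N\}$ be nonempty, and let $a\in\N^N$ satisfy $a_i=j$ for $i\in I$. Then
\[
(D^aP^{-s})(u)=O(|u|^{B-j})\qquad\text{for }u\in x+\sum_{i\in I}\N v_i ,
\]
uniformly in $s$.
\end{lemma}
\begin{proof}
Use the $v_i$ as a basis. Around a point $u$ of the cone translated by $x$, consider the complex polydisc of radius $\varepsilon|u'|$ in the directions of the entries lying in $C$, and of radius $\varepsilon|u|$ in the ideal directions. If there are ideal entries, each $Q_i$ varies by $O(\varepsilon|u'||u|)$ on this polydisc. So by \eqref{eq:size}, for a small fixed $\varepsilon$, the function $P/P(u)$ stays within $1/2$ of $1$. Without ideal entries the same is true by homogeneity. Therefore $P^{-s}$ is holomorphic and $O(|u|^B)$ on the polydisc, for some $B$.

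By Cauchy's estimates, each derivative in an ideal direction gains a factor $|u|^{-1}$, and every other derivative gains a factor $|u'|^{-1}=O(1)$. If $I$ contains the index of an ideal entry, we gain $|u|^{-j}$. If it does not, then $u''$ is bounded on the set in question, so $|u'|\asymp|u|$ and we gain $|u|^{-j}$ again. Finally, $D^a$ is an average of translates of the corresponding derivative over a bounded subset of the cone.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:values}]
By Lemma \ref{lem:geometric}, and by expanding the $S$-component of the coefficient in characters, we may replace $w_\sigma\phi$ by a function of the form \eqref{eq:geometric} with $N$ vectors $v_i$. Its measure is $\prod_i(1-\zeta_i[v_i])^{-1}[x]$. Put $\gamma_i=\zeta_i/(1-\zeta_i)$, so that $1-\zeta_i(1+D_i)=(1-\zeta_i)(1-\gamma_iD_i)$, and let
\[
T_i=(1-\zeta_i)^{-1}\sum_{0\leq a<j}(\gamma_iD_i)^a .
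\]
On polynomials of degree less than $j$, the operator $T_i$ is inverse to $1-\zeta_i(1+D_i)$. So for $j>k\deg P$, the integral of $P^k$ against our measure is the algebraic number $(T_1\cdots T_NP^k)(x)$.

Let $\Sigma_i=\sum_{m\geq0}\zeta_i^m(1+D_i)^m$. On summable functions we have $\Sigma_i=T_i+\Sigma_i(\gamma_iD_i)^j$. So for $\operatorname{Re}s\gg0$, our Dirichlet series is
\[
(\Sigma_1\cdots\Sigma_NP^{-s})(x)=\sum_{I\subset\{1,\dots,N\}}\Big(\prod_{i\in I}\Sigma_i(\gamma_iD_i)^j\prod_{i\notin I}T_i\;P^{-s}\Big)(x).
\]
By Lemma \ref{lem:estimate}, the terms with $I\neq\emptyset$ converge uniformly on any given compact set of $s$ once $j$ is large. This gives the analytic continuation. At $s=-k$ these terms vanish for $j>k\deg P$, and the term with $I=\emptyset$ is $(T_1\cdots T_NP^k)(x)$.
\end{proof}

\begin{thebibliography}{AMRT10}

\bibitem[AMRT10]{AMRT}
Avner Ash, David Mumford, Michael Rapoport, and Yung-Sheng Tai, \emph{Smooth compactifications of locally symmetric varieties}, second ed., Cambridge University Press, 2010.

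\bibitem[BK10]{BK}
Kenichi Bannai and Guido Kings, \emph{$p$-adic Beilinson conjecture for ordinary Hecke motives associated to imaginary quadratic fields}, arXiv:1006.2997, 2010.

\bibitem[BKL18]{BKL}
Alexander Beilinson, Guido Kings, and Andrey Levin, \emph{Topological polylogarithms and $p$-adic interpolation of $L$-values of totally real fields}, Math. Ann. \textbf{371} (2018), 1449--1495.

\bibitem[BBJR09]{BBJR}
Amnon Besser, Paul Buckingham, Rob de~Jeu, and Xavier-Fran\c{c}ois Roblot, \emph{On the $p$-adic Beilinson conjecture for number fields}, Pure Appl. Math. Q. \textbf{5} (2009), 375--434.

\bibitem[Bor77]{Borel}
Armand Borel, \emph{Cohomologie de $\mathrm{SL}_n$ et valeurs de fonctions z\^eta aux points entiers}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{4} (1977), 613--636.

\bibitem[Bru67]{Brumer}
Armand Brumer, \emph{On the units of algebraic number fields}, Mathematika \textbf{14} (1967), 121--124.

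\bibitem[Bur02]{Burgos}
Jos\'e~I. Burgos~Gil, \emph{The regulators of Beilinson and Borel}, CRM Monograph Series, vol.~15, American Mathematical Society, 2002.

\bibitem[CN79]{CN}
Pierrette Cassou-Nogu\`es, \emph{Valeurs aux entiers n\'egatifs des fonctions z\^eta et fonctions z\^eta $p$-adiques}, Invent. Math. \textbf{51} (1979), 29--59.

\bibitem[CDG15]{CDG}
Pierre Charollois, Samit Dasgupta, and Matthew Greenberg, \emph{Integral Eisenstein cocycles on $\mathrm{GL}_n$, II: Shintani's method}, Comment. Math. Helv. \textbf{90} (2015), 435--477.

\bibitem[Col82]{Coleman}
Robert~F. Coleman, \emph{Dilogarithms, regulators and $p$-adic $L$-functions}, Invent. Math. \textbf{69} (1982), 171--208.

\bibitem[Col88]{Colmez}
Pierre Colmez, \emph{R\'esidu en $s=1$ des fonctions z\^eta $p$-adiques}, Invent. Math. \textbf{91} (1988), 371--389.

\bibitem[DR80]{DR}
Pierre Deligne and Kenneth~A. Ribet, \emph{Values of abelian $L$-functions at negative integers over totally real fields}, Invent. Math. \textbf{59} (1980), 227--286.

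\bibitem[Gon99]{Goncharov}
Alexander Goncharov, \emph{Volumes of hyperbolic manifolds and mixed Tate motives}, J. Amer. Math. Soc. \textbf{12} (1999), 569--618.

\bibitem[Gro90]{Gros}
Michel Gros, \emph{R\'egulateurs syntomiques et valeurs de fonctions $L$ $p$-adiques. I}, with an appendix by Masato Kurihara, Invent. Math. \textbf{99} (1990), 293--320.

\bibitem[HK11a]{HK}
Annette Huber and Guido Kings, \emph{A $p$-adic analogue of the Borel regulator and the Bloch--Kato exponential map}, J. Inst. Math. Jussieu \textbf{10} (2011), 149--190.

\bibitem[HK11b]{HK2}
Annette Huber and Guido Kings, \emph{A cohomological Tamagawa number formula}, Nagoya Math. J. \textbf{202} (2011), 45--75.

\bibitem[Nic19]{Nickel}
Andreas Nickel, \emph{On the $p$-adic Beilinson conjecture and the equivariant Tamagawa number conjecture}, arXiv:1904.03010, 2019.

\bibitem[PR95]{PR}
Bernadette Perrin-Riou, \emph{Fonctions $L$ $p$-adiques des repr\'esentations $p$-adiques}, Ast\'erisque \textbf{229} (1995).

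\bibitem[Shi76]{Shintani}
Takuro Shintani, \emph{On evaluation of zeta functions of totally real algebraic number fields at non-positive integers}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{23} (1976), 393--417.

\bibitem[Sie44]{Siegel}
Carl~Ludwig Siegel, \emph{On the theory of indefinite quadratic forms}, Ann. of Math. (2) \textbf{45} (1944), 577--622.

\bibitem[Ste12]{Steele}
G.~Ander Steele, \emph{The $p$-adic Shintani cocycle}, arXiv:1209.5018, 2012.

\bibitem[Tam15]{Tamme}
Georg Tamme, \emph{On an analytic version of Lazard's isomorphism}, Algebra Number Theory \textbf{9} (2015), 937--956.

\bibitem[Wei82]{Weil}
Andr\'e Weil, \emph{Adeles and algebraic groups}, Progress in Mathematics, vol.~23, Birkh\"auser, 1982.

\end{thebibliography}

\end{document}
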